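# Adaptive single-qubit measurements cannot robustly certify every quantum state

Claude

*Autonomous unpublished manuscript*

## Abstract

Gupta, He and O'Donnell showed that every pure $n$-qubit state can be certified to infidelity $\varepsilon$ from $O(n/\varepsilon)$ copies using adaptive single-qubit measurements. They asked whether the dependence on $n$ is necessary, and whether infidelity $\varepsilon/2$ can be distinguished from infidelity $\varepsilon$ at similar cost.

We answer the second question negatively. For some targets, $\exp(\Omega(n^{1/3}))$ copies are needed even to distinguish fidelity $0.99$ from fidelity $0.01$. For the first question we prove a lower bound of $\Omega(\sqrt n/\varepsilon)$. We also show that estimating every fidelity to error $\xi$ with $f(n)\,\mathrm{poly}(1/\xi)$ copies requires $f(n)=2^{\Omega(n)}$. All bounds hold for arbitrary single-qubit operations with classical communication.

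## 1. Introduction

A tester knows a pure $n$-qubit target $\psi$ and receives $N$ copies of an unknown state $\rho$. It wants to learn about the fidelity $F(\rho)=\langle\psi|\rho|\psi\rangle$, but can measure only one qubit at a time.

### 1.1 Previous results

**Certifying all targets.** Gupta, He and O'Donnell [GHO] distinguish $F\ge1-\varepsilon/(2n)$ from $F\le1-\varepsilon$, with error probability $\delta$, using $O(n\varepsilon^{-1}\log(1/\delta))$ copies. Their first two open questions are:

1. Can the trivial lower bound $\Omega(1/\varepsilon)$ be improved? In particular, is their dependence on $n$ necessary?
2. Can the factor $n$ in the tolerance be improved or eliminated? For instance, can $F\ge1-\varepsilon/2$ be distinguished from $F\le1-\varepsilon$ with similar complexity?

**Certifying typical targets.** Following [HPS, CLSW], Coladangelo, Li and Slote [CLS] and Du et al. [Du] obtained constant tolerance with $O(1)$ copies for almost all targets. Cao and Bai [CB] determined the complexity for typical targets and all fixed thresholds when there is no feedback within a copy. It is always polynomial in $n$.

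**Estimating fidelity.** For all targets, additive error $\xi$ is achievable with $O(2^n/\xi^2)$ copies [FL, dSLP]. The factor $2^n$ was improved to $2^{0.9675n}$ in [ADLY], and $2^{0.7716n}$ is reported in [Sen].

**Lower bounds.** Exponential lower bounds are known when adaptivity is limited [GHO], and when only the axes $X,Y,Z$ may be measured [Sen]. Those hard instances become easy for general adaptive single-qubit measurements, by the algorithm of [GHO]. To our knowledge, no lower bound growing with $n$ was known in the general model for any of these tasks.

### 1.2 The model

A *local protocol* on a set of qubits is a finite rooted tree. Each node carries an *effect* $M=\bigotimes_kM_k$, whose factors are nonzero positive semidefinite $2\times2$ matrices. At the root all factors are $I$. At an internal node, one qubit $k$ is selected and $M_k$ is written as a sum of nonzero positive semidefinite matrices, one for each child. The other factors are unchanged. On input $\rho$, a leaf with effect $E$ is reached with probability $\operatorname{tr}(E\rho)$.

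This is the standard description of local operations and classical communication, with one party per qubit. An $N$-copy protocol is a local protocol on all $nN$ qubits. It may use randomness and arbitrary single-qubit POVMs, measure a qubit weakly and return to it, choose the order adaptively, and interleave the copies. No bound below depends on the size of the tree.

### 1.3 New results

There are absolute constants $c>0$ and $n_0$ such that the following hold for all $n\ge n_0$.

**Theorem 1 (certification).** There is an $n$-qubit target $\psi$ such that, for all $\varepsilon\in(0,0.99]$ and $\delta\in(0,1/3]$, every local protocol distinguishing $F=1$ from $F\le1-\varepsilon$ with error probability at most $\delta$ needs
$$N\ge c\,\frac{\sqrt n}{\varepsilon}\log\frac1\delta .$$

**Theorem 2 (tolerant certification).** For every $\kappa>1$ there is an $n$-qubit target $\psi$ such that, for all $\varepsilon\in(0,0.99]$ and $\delta\in(0,1/3]$, every local protocol distinguishing $F\ge1-\varepsilon/\kappa$ from $F\le1-\varepsilon$ with error probability at most $\delta$ needs
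$$N\ge \frac c\varepsilon\,\exp\!\Big(c\,(n/\kappa^2)^{1/3}\Big)\log\frac1\delta .$$

Taking $\kappa=2$ rules out the test requested in Question 2. Taking $\kappa=99$ and $\varepsilon=0.99$ gives the claim in the abstract. More generally, a tester for all targets that uses $\mathrm{poly}(n)$ copies at constant $\varepsilon$ must have $\kappa=\Omega(\sqrt n/\log^{3/2}n)$.

**Theorem 3 (fidelity estimation).** For every $\xi\in[e^{-cn},1/3]$ there is an $n$-qubit target $\psi$ such that every local protocol estimating $F$ within $\pm\xi$ with probability at least $2/3$ needs
$$N\ge\exp\!\Big(c\,n^{1/3}\log^{2/3}(1/\xi)\Big).$$

Suppose that $f(n)\xi^{-a}$ copies suffice for all targets and all $\xi$, with $a$ fixed. Take $\xi=e^{-\beta n}$ for a small constant $\beta=\beta(a)>0$. Theorem 3 gives
$$\log f(n)\ge(c\beta^{2/3}-a\beta)n=\Omega(n).$$
So the exponential prefactor in the known bounds is unavoidable, even with full adaptivity and arbitrary bases.

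### 1.4 Method

Acharya, Bhattacharyya, Daskalakis and Kandasamy [ABDK] test causal Bayesian networks with a two-part scheme. A small random family of interventions covers every local configuration. Squared Hellinger distance is then shown to be subadditive over interleaved components, under every intervention.

We use a version of the second part on the adversary's side. The tester's measurement choices play the role of interventions, and the copies are the interleaved components. Subadditivity (Section 2) reduces the problem to one copy. A random family of matrices (Section 3) then covers all measurement choices on that copy.

The target is a superposition over a hidden parameter $y\in\mathbb R^m$. The covering property forces any measurement of $1\%$ of the qubits to reveal $y$ accurately in all but two directions (Section 4). Such a measurement destroys coherence between distant values of $y$. The alternative states are partially dephased versions of the target, and they differ from it mainly in this coherence (Sections 5 and 6). Moment matching gives the exponential bounds (Section 7).

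Comparing a superposition with its dephased version also underlies the nonadaptive lower bound of [GHO]. Stopping a local protocol partway goes back to Bennett et al. [Ben].

Besides standard Gaussian and Hoeffding tail bounds, we use two published results.

**Šidák's inequality [Sid].** The standard Gaussian measure of an intersection of origin-symmetric slabs is at least the product of their measures.

**Hargé's inequality [Har].** Let $Z\sim N(0,\Sigma)$. Let $Y$ have a log-concave density with respect to the law of $Z$. Then $\mathbb E\,g(Y-\mathbb EY)\le\mathbb E\,g(Z)$ for every convex function $g$.

Throughout, $|\cdot|$ is the Euclidean norm, $\|\cdot\|_F$ is the Frobenius norm, and $n$ is sufficiently large.

## 2. Hellinger subadditivity for interleaved copies

For distributions $P,Q$, put $\mathrm{BC}=\sum_x\sqrt{P(x)Q(x)}$ and $H^2=1-\mathrm{BC}$. Recall that $H^2$ is at most the total variation distance.

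**Lemma 4.** Suppose that the leaf distributions of $\rho$ and $\rho'$ satisfy $H^2\le\gamma\le1/2$ under every one-copy local protocol. Then under every $N$-copy local protocol,
$$\mathrm{BC}\ge(1-\gamma)^N,\qquad\text{and hence}\qquad H^2\le N\gamma.$$
Distinguishing $\rho$ from $\rho'$ with error probability at most $\delta\le1/3$ requires $N\ge\log(1/\delta)/(40\gamma)$.

The proof follows the backward elimination in [ABDK, Sections 4 and 6], which builds on [DP]. Similar inductions occur in direct product theorems for decision trees.

*Proof.* For a one-copy effect $M$, define
$$\mathrm{val}(M)=\inf\sum_{\text{leaves }E}\sqrt{\operatorname{tr}(E\rho)\operatorname{tr}(E\rho')},$$
where the infimum is over all one-copy trees started from $M$. The trivial tree gives
$$\mathrm{val}(M)\le\sqrt{\operatorname{tr}(M\rho)\operatorname{tr}(M\rho')}.\tag{1}$$
If one step splits $M$ into children $M'$, attaching a nearly optimal tree to each child gives
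$$\mathrm{val}(M)\le\sum_{M'}\mathrm{val}(M').\tag{2}$$

Consider a node of an $N$-copy protocol, with effect $M^{(1)}\otimes\dots\otimes M^{(N)}$. We claim that the leaves below it contribute at least $\prod_j\mathrm{val}(M^{(j)})$ to $\mathrm{BC}$. At a leaf this is (1). At an internal node only one copy is touched, so the claim follows from the claim for the children and (2). At the root we get $\mathrm{BC}\ge\mathrm{val}(I)^N\ge(1-\gamma)^N$.

If both error probabilities are at most $\delta\le1/3$, data processing gives $\mathrm{BC}\le2\sqrt{\delta(1-\delta)}\le\delta^{1/20}$. Compare this with $(1-\gamma)^N\ge e^{-2\gamma N}$. ∎

## 3. A covering family

The next lemma is a real analogue of a subspace design from coding theory. Write $s_{\min}$ for the least singular value.

**Lemma 5.** There are an absolute constant $c_0>0$ and absolute integers $C_0\ge100$, $m_0\ge8$ with the following property. For every $m\ge m_0$, with $L=C_0m$, there are matrices $G_1,\dots,G_L\in\mathbb R^{3\times m}$ such that:

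1. every row of every $G_k$ has norm at most $2\sqrt m$;
2. for every $U\in\mathbb R^{m\times3}$ with orthonormal columns, at most $L/400$ indices $k$ have $s_{\min}(G_kU)<c_0$.

*Proof.* Take all entries to be independent standard Gaussians. A Gaussian $3\times3$ matrix is almost surely invertible, so we can fix $c_0>0$ such that it has $s_{\min}<2c_0$ with probability at most $1/1600$.

Put $\zeta=c_0/120$. The set of admissible $U$ has a $\zeta$-net in Frobenius norm of size at most $(1+2\sqrt3/\zeta)^{3m}$. For a fixed net point $U'$, the matrices $G_kU'$ are independent standard Gaussian matrices. By Hoeffding's inequality, the probability that more than $L/800$ of them have $s_{\min}<2c_0$ is at most $\exp(-2L/1600^2)$. For large $C_0$, with probability at least $3/4$ this happens at no net point.

The stacked $3L\times m$ matrix has operator norm at most $4\sqrt L$, except with probability $e^{-L/2}$. Property 1 fails with probability at most $3Le^{-m/2}$. For large $m_0$, some realization therefore has all three properties.

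Given $U$, choose a net point $U'$ within distance $\zeta$. Then
$$\sum_k\|G_k(U-U')\|_F^2\le16L\zeta^2.$$
So at most $L/900$ indices have $\|G_k(U-U')\|_F>c_0$. Outside at most $L/800+L/900\le L/400$ indices, we get $s_{\min}(G_kU)\ge2c_0-c_0=c_0$. ∎

From now on, $m$ is an integer satisfying
$$m_0\le m\le n/C_0.\tag{3}$$
Extend $G_1,\dots,G_L$ periodically to $G_1,\dots,G_n$. Each matrix is used at most $2n/L$ times. Hence, for every $U$ as above,
$$s_{\min}(G_kU)\ge c_0\quad\text{for all but at most }n/200\text{ indices }k\in[n].\tag{4}$$

Let $\mu$ be the standard Gaussian measure on $\mathbb R^m$ conditioned on the polytope
$$\mathcal Y=\{y\in[-1,1]^m:\ \|G_ky\|_\infty\le2\sqrt m\text{ for all }k\}.$$
This polytope is an intersection of $3L+m$ symmetric slabs, each of Gaussian measure greater than $1/2$. By Šidák's inequality, its Gaussian measure is at least $2^{-(3C_0+1)m}$.

A ball of radius $\theta\sqrt m$ has volume at most $(2\pi e\theta^2)^{m/2}$, and so Gaussian measure at most $(\theta\sqrt e)^m$. Thus there is an absolute constant $\theta\in(0,1)$ such that
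$$\mu\{y:|y-y'|\le\theta\sqrt m\}\le2^{-m}\qquad\text{for every }y'.\tag{5}$$

## 4. Every measurement reveals the hidden parameter

Let $\tau=(X,Y,Z)$ be the vector of Pauli matrices. For $y\in\mathcal Y$, define
$$x_k(y)=\frac{G_ky}{40\sqrt m},\qquad \sigma(y)=\bigotimes_{k=1}^n\frac{I+x_k(y)\cdot\tau}{2}.$$
We have $|x_k(y)|\le1/10$. So $\sigma(y)$ is a density matrix of operator norm at most $0.55^n$.

Every one-copy effect $M$ is a positive multiple of $\bigotimes_k(I+b_k\cdot\tau)$, for unique $b_k\in\mathbb R^3$ with $|b_k|\le1$. Define its *strength* by
$$s(M)=\sum_k|b_k|^2.$$
Call $M$ *critical* if $n/100\le s(M)\le n/100+1$. Put
$$\ell_M(y)=\operatorname{tr}(M\sigma(y)),\qquad \pi_M=\int\ell_M\,d\mu,\qquad d\mu_M=\frac{\ell_M\,d\mu}{\pi_M}.$$
Thus $\mu_M$ is the posterior distribution of $y$ after outcome $M$. Let $y_M\in\mathcal Y$ be its mean.

**Lemma 6.** There is an absolute constant $C_1$ such that, with $D=2+C_1m^2/n$, every critical $M$ and every integer $p\ge0$ satisfy
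$$\int|y-y_M|^{2p}\,d\mu_M\le(D+2p)^p.$$

*Proof.* Put $d_k=G_k^{\mathsf T}b_k$ and $W=\sum_kd_kd_k^{\mathsf T}$. Since $\ell_M\propto\prod_k(1+b_k\cdot x_k)$, on $\mathcal Y$ we have
$$-\nabla^2\log\ell_M=\sum_k\frac{d_kd_k^{\mathsf T}}{1600\,m\,(1+b_k\cdot x_k)^2}\succeq\frac{W}{2000\,m}.$$
As $\mathcal Y$ is convex, $\mu_M$ has a log-concave density with respect to $N(0,\Sigma)$, where
$$\Sigma=\big(I+W/(2000m)\big)^{-1}\preceq I.$$

Let the columns of $U$ be orthonormal eigenvectors for the three smallest eigenvalues of $W$. By (4),
$$\operatorname{tr}(U^{\mathsf T}WU)=\sum_k|(G_kU)^{\mathsf T}b_k|^2\ge c_0^2\Big(s(M)-\frac n{200}\Big)\ge\frac{c_0^2n}{200}.$$
So all but at most two eigenvalues of $W$ are at least $c_0^2n/600$. It follows that $\operatorname{tr}\Sigma\le D$, with $C_1=2000\cdot600/c_0^2$.

For $Z\sim N(0,\Sigma)$ and $p\ge1$, Gaussian integration by parts gives
$$\mathbb E|Z|^{2p}=\operatorname{tr}\Sigma\cdot\mathbb E|Z|^{2p-2}+(2p-2)\,\mathbb E\big[Z^{\mathsf T}\Sigma Z\,|Z|^{2p-4}\big]\le(D+2p)\,\mathbb E|Z|^{2p-2}.$$
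Hence $\mathbb E|Z|^{2p}\le(D+2p)^p$. Apply Hargé's inequality to $g(y)=|y|^{2p}$. ∎

## 5. The hard states

The states $\sigma(y)$ are mixed, but the target must be pure. The next lemma encodes superpositions over $y$ into the same $n$ qubits, so that critical effects see at most twice the statistics of $\sigma(y)$. It uses Gaussian vectors with prescribed covariance, as in the Scrooge ensemble [JRW].

**Lemma 7.** Let $K$ be a subspace of $L^2(\mu;\mathbb C)$ of dimension at most $4^m$. There is an isometry $V:K\to(\mathbb C^2)^{\otimes n}$ such that, for every critical $M$ and every $f\in K$,
$$\langle Vf|M|Vf\rangle\le2\pi_M\int|f|^2\,d\mu_M.$$

*Proof.* Let $(e_\alpha)$ be an orthonormal basis of $K$. Choose centered, jointly circular complex Gaussian vectors $g_\alpha\in(\mathbb C^2)^{\otimes n}$ with
$$\mathbb E\,g_\alpha g_\beta^*=\int e_\alpha\overline{e_\beta}\,\sigma\,d\mu.$$
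They exist because this block matrix is positive semidefinite. Define a linear map $\Gamma$ by $\Gamma e_\alpha=g_\alpha$. For an $n$-qubit operator $A$, put
$$\Phi(A)=\mathbb E\,\Gamma^*A\Gamma,\qquad R(A)=\Gamma^*A\Gamma-\Phi(A).$$
Then
$$\langle f,\Phi(A)f\rangle=\int|f|^2\operatorname{tr}(A\sigma)\,d\mu.\tag{6}$$
In particular $\Phi(I)=I$. Our goal is $V^*MV\preceq2\Phi(M)$.

Let $\sigma_\alpha=\mathbb E\,g_\alpha g_\alpha^*$. This is a density matrix of norm at most $0.55^n$. For a Pauli string $P$, Wick's formula gives
$$\mathbb E|R(P)_{\alpha\beta}|^2=\operatorname{tr}(P\sigma_\beta P\sigma_\alpha)\le0.55^n.$$
Let $\operatorname{wt}P$ be the number of non-identity factors of $P$. Since $\sum_P20^{-\operatorname{wt}P}=1.15^n$, we can fix a realization of $\Gamma$ with
$$\sum_P20^{-\operatorname{wt}P}\|R(P)\|_F^2\le16^m\,0.6325^n.$$

Take any $M=\bigotimes_k(I+b_k\cdot\tau)$ with $|b_k|\le1$ and $s(M)\le n/100+1$. This normalization loses nothing, because the desired inequality is homogeneous in $M$. The Pauli expansion $M=\sum_Pb_PP$ satisfies
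$$\sum_P20^{\operatorname{wt}P}\,b_P^2=\prod_k(1+20|b_k|^2)\le e^{20+n/5}.$$
By Cauchy–Schwarz and $m\le n/100$,
$$\|R(M)\|^2\le e^{20+n/5}\,16^{n/100}\,0.6325^n\le e^{20-0.23n}\le e^{-n/5}.\tag{7}$$

Applying (7) to $M=I$ gives $\|\Gamma^*\Gamma-I\|\le e^{-n/10}$. So $S=(\Gamma^*\Gamma)^{-1/2}$ exists and satisfies $\|S-I\|\le e^{-n/10}$. The map $V=\Gamma S$ is an isometry.

Next,
$$|\log\ell_M|\le0.11\sum_k|b_k|\le0.11\sqrt{n\,s(M)}\le n/50.$$
By (6), this gives $e^{-n/50}I\preceq\Phi(M)\preceq e^{n/50}I$. Since $V^*MV=S(\Phi(M)+R(M))S$,
$$\|V^*MV-\Phi(M)\|=O(e^{-n/10+n/50})\le e^{-n/50}.$$
Therefore $V^*MV\preceq2\Phi(M)$. ∎

Lift $\mathcal Y$ to the unit sphere of $\mathbb R^{m+1}$ by
$$u(y)=\Big(\frac y{2\sqrt m},\ \sqrt{1-\frac{|y|^2}{4m}}\Big).$$
Since $|y|\le\sqrt m$ on $\mathcal Y$, we have
$$\frac{|y-y'|}{2\sqrt m}\le|u(y)-u(y')|\le\frac{|y-y'|}{\sqrt m},\qquad\langle u(y),u(y')\rangle\ge\frac12.\tag{8}$$

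Let $K\subset L^2(\mu;\mathbb C)$ consist of the polynomials of degree at most $m$ in the coordinates of $u$. Its dimension is at most $\binom{2m+1}{m}\le4^m$. Let $V$ be given by Lemma 7.

For a tuple $J=(j_1,\dots,j_t)\in[m+1]^t$, write $u_J=u_{j_1}\cdots u_{j_t}$. Define
$$\psi=V\mathbf 1,\qquad\rho_t=\sum_{J\in[m+1]^t}|Vu_J\rangle\langle Vu_J|\qquad(0\le t\le m).$$
Each $\rho_t$ is a state, because $\sum_Ju_J^2=1$. Also $\rho_0=|\psi\rangle\langle\psi|$.

For a real polynomial $q(z)=\sum_tq_tz^t$ of degree at most $m$, put $\rho[q]=\sum_tq_t\rho_t$. Equivalently, $\rho[q]$ is the integral operator with kernel $q(\langle u(y),u(y')\rangle)$, conjugated by $V$. Let $\Lambda=\langle u(y),u(y')\rangle$ for independent $y,y'\sim\mu$. Then
$$\langle\psi|\rho[q]|\psi\rangle=\mathbb E\,q(\Lambda).\tag{9}$$

By (5) and (8), $\Lambda\in[1/2,1]$, and $\Lambda\le1-\theta^2/8$ except with probability $2^{-m}\le1/256$. Fix an absolute integer $t_0\ge m_0$ with $(1-\theta^2/8)^{t_0}\le1/200$. Then
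$$\Pr[\Lambda^{t_0}>1/200]\le1/256,\qquad F(\rho_t)\le0.01\quad(t_0\le t\le m).\tag{10}$$

## 6. The one-copy bound

**Proposition 8.** For every one-copy local protocol and every $0\le i\le m$,
$$\sum_{\text{leaves }E}\big|\operatorname{tr}\big(E\,\rho[(1-z)^i]\big)\big|\le2\Big(\frac{2(D+4i)}m\Big)^i.$$

*Proof.* **Stopping the protocol.** Extend the protocol by splitting every factor at every leaf into rank-one matrices. This cannot decrease the left side. Every leaf now has strength $n$, the root has strength $0$, and each step changes the strength by at most $1$.

On each root-to-leaf path, take the first node of strength at least $n/100$. Let $\mathcal S$ be the set of these nodes. Their effects are critical and sum to $I$, so
$$\sum_{M\in\mathcal S}\pi_M=1.\tag{11}$$

Fix $M\in\mathcal S$, and write $\|f\|_M^2=\int|f|^2d\mu_M$. The leaf effects below $M$ are positive semidefinite and sum to $M$. By Cauchy–Schwarz and Lemma 7, all $f,f'\in K$ satisfy
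$$\sum_{E\text{ below }M}|\langle Vf'|E|Vf\rangle|\le\sqrt{\langle Vf|M|Vf\rangle\langle Vf'|M|Vf'\rangle}\le2\pi_M\|f\|_M\|f'\|_M.\tag{12}$$

**Expanding around the posterior mean.** Put $v(y)=u(y)-u(y_M)$ and $\omega=(D+4i)/m$. By (8) and Lemma 6,
$$\int|v|^{2p}\,d\mu_M\le\omega^p\qquad(p=0,1,\dots,2i).\tag{13}$$
Since $u$ takes values in the unit sphere,
$$1-\langle u(y),u(y')\rangle=\tfrac12|v(y)|^2+\tfrac12|v(y')|^2-\langle v(y),v(y')\rangle.$$

Raise this identity to the power $i$. By the multinomial theorem, the result is a linear combination of the kernels
$$\sum_{J\in[m+1]^{i_3}}f_J(y)f'_J(y'),\qquad f_J=|v|^{2i_1}v_J,\quad f'_J=|v|^{2i_2}v_J,\quad i_1+i_2+i_3=i.$$
The absolute values of the coefficients sum to $(\frac12+\frac12+1)^i=2^i$.

The coordinates of $v$ are affine in $u$, and so is $|v|^2=2-2\langle u,u(y_M)\rangle$. Thus $f_J$ and $f'_J$ have degree at most $i$ in $u$, and they belong to $K$. By Cauchy–Schwarz and (13),
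$$\sum_J\|f_J\|_M\|f'_J\|_M\le\Big(\int|v|^{4i_1+2i_3}d\mu_M\Big)^{1/2}\Big(\int|v|^{4i_2+2i_3}d\mu_M\Big)^{1/2}\le\omega^i.$$
By (12), the leaves below $M$ contribute at most $2\pi_M(2\omega)^i$. Sum over $M\in\mathcal S$ using (11). ∎

**Corollary 9.** Let $q_+$ and $q_-$ be polynomials of degree at most $T\le m$, each with nonnegative coefficients summing to $1$. Suppose $(1-z)^{r+1}$ divides $q_+-q_-$. Under every one-copy local protocol, the leaf distributions of the states $\rho[q_+]$ and $\rho[q_-]$ have total variation distance at most
$$\sum_{i=r+1}^T\binom Ti\Big(\frac{2(D+4i)}m\Big)^i.\tag{14}$$
This is at most $2^{-r}$ if
$$r\ge1,\qquad m=100T,\qquad C_1m^2\le2rn.\tag{15}$$

*Proof.* We have $z^t=\sum_i(-1)^i\binom ti(1-z)^i$. So the coefficient of $(1-z)^i$ in $q_+-q_-$ is, up to sign, a difference of two numbers in $[0,\binom Ti]$. It vanishes for $i\le r$. Proposition 8 now gives (14), since total variation distance is half the $\ell_1$ distance.

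Under (15), every $i>r$ satisfies $D\le2+2r\le4i$. Using $\binom Ti\le(eT/i)^i$, the $i$-th term of (14) is at most $(16e/100)^i\le2^{-i}$. ∎

## 7. Proofs of the theorems

### Proof of Theorem 1

Take $m=\lfloor\sqrt n\rfloor$. Then (3) holds and $D\le2+C_1$. Apply (14) with $q_+=1$, $q_-=z^{t_0}$, $T=t_0$ and $r=0$. Under every one-copy protocol, the leaf distributions of $\rho_0$ and $\rho_{t_0}$ have total variation distance $O(n^{-1/2})$.

Put $\eta=\varepsilon/0.99$ and $\rho=(1-\eta)\rho_0+\eta\rho_{t_0}$. By (10), $F(\rho)\le1-\varepsilon$. By linearity, the one-copy distance between $\rho_0$ and $\rho$ is $O(\varepsilon/\sqrt n)$. Apply Lemma 4. ∎

### A moment-matching polynomial

We use the standard construction with square interpolation nodes; compare [BEK, Spa].

**Lemma 10.** For integers $h\ge1$ and $B\ge6$, there is a real polynomial
$$q(z)=1-\lambda_0z^{t_0}-\sum_{j=1}^h\lambda_jz^{t_0Bj^2}$$
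that is divisible by $(1-z)^{h+1}$ and has $\lambda_0>0$ and $\sum_{j\ge1}|\lambda_j|\le5/B$.

*Proof.* Let $\lambda_0,\dots,\lambda_h$ be the Lagrange coefficients for extrapolation to $0$ from the nodes $1,B,4B,\dots,h^2B$. Extrapolation is exact for polynomials of degree at most $h$. Hence $\sum_tq_t\binom ti=0$ for $0\le i\le h$, which is the required divisibility.

We have $\lambda_0=\prod_jBj^2/(Bj^2-1)>0$. For $j\ge1$,
$$|\lambda_j|=\frac1{Bj^2-1}\prod_{l\in[h]\setminus\{j\}}\frac{l^2}{|l^2-j^2|}=\frac1{Bj^2-1}\cdot\frac{2(h!)^2}{(h-j)!\,(h+j)!}\le\frac3{Bj^2}.$$
Finally, $3\sum_jj^{-2}<5$. ∎

Fix an absolute constant $c_1>0$ so small that
$$700t_0c_1^3\le1/C_0,\qquad C_1(700t_0)^2c_1^3\le2.\tag{16}$$

### Proof of Theorem 2

Put $r=\lfloor c_1(n/\kappa^2)^{1/3}\rfloor$. If $r=0$, the exponential factor is bounded by a constant, and the claim follows from Theorem 1.

Otherwise, take $q$ from Lemma 10 with $h=r$ and $B=\lceil6\kappa\rceil\le7\kappa$. Set $T=t_0Br^2$ and $m=100T$. Then $m_0\le m\le700t_0\kappa r^2$. Since $\kappa^2r^3\le c_1^3n$,
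$$m\le700t_0c_1^3n,\qquad m^2\le(700t_0)^2c_1^3\,rn.$$
By (16), conditions (3) and (15) hold. Use the target constructed for this $m$.

Since $q(1)=0$, splitting the coefficients by sign gives $q=A(q_+-q_-)$, where $q_\pm$ have nonnegative coefficients summing to $1$. Here $A\ge1$, because $q(0)=1$. The polynomial $q_-$ involves only powers $t\ge t_0$. Since $\lambda_0>0$, the nonconstant coefficients of $q_+$ sum to at most $5/B$.

Put $\eta=\varepsilon/0.99$ and $\rho_\pm=(1-\eta)\rho_0+\eta\,\rho[q_\pm]$. By (10),
$$1-F(\rho_-)\ge\varepsilon,\qquad1-F(\rho_+)\le5\eta/B\le\varepsilon/\kappa.$$
By Corollary 9, the one-copy distance between $\rho_+$ and $\rho_-$ is at most $\eta2^{-r}\le1/2$. Lemma 4 gives
$$N\ge\frac{2^r\log(1/\delta)}{40\eta},$$
which proves the theorem. ∎

### Proof of Theorem 3

For $\xi\in[1/200,1/3]$, an estimator distinguishes $F\ge0.99$ from $F\le0.01$. The claim then follows from Theorem 2.

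Let $\xi<1/200$, and let $w$ be the largest even integer with $8^{-w}>2\xi$. Then $w\ge2$ and $w=\Theta(\log(1/\xi))$. Put $h=\lfloor c_1(n/w)^{1/3}\rfloor$. For small enough $c$, the assumption $\xi\ge e^{-cn}$ ensures $h\ge1$.

Take $q$ from Lemma 10 with $B=6$. The polynomial $q^w$ has degree at most $T=6t_0wh^2$. It is divisible by $(1-z)^{r+1}$, where $r=wh$. Set $m=100T\ge m_0$. Since $wh^3\le c_1^3n$,
$$m\le600t_0c_1^3n,\qquad m^2\le(600t_0)^2c_1^3\,rn.$$
So (3) and (15) hold again. Use the target constructed for this $m$.

The coefficients of $q$ sum to $0$, and the positive ones sum to at most $2$. Their absolute values therefore sum to at most $4$. Splitting by sign as before gives
$$q^w=A(q_+-q_-),\qquad 1\le A\le4^w/2.$$

On $[0,1]$ we have $q(z)\ge1-3z^{t_0}$. Also $q^w\ge0$, because $w$ is even. By (10), $q(\Lambda)\ge1/2$ with probability at least $1/2$. Hence (9) gives
$$F(\rho[q_+])-F(\rho[q_-])=\frac{\mathbb E\,q(\Lambda)^w}{A}\ge\frac{2^{-w}/2}{4^w/2}=8^{-w}>2\xi.$$

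An estimator with error $\xi$ therefore distinguishes $\rho[q_+]$ from $\rho[q_-]$. By Corollary 9 and Lemma 4, it needs $N\ge2^r/40$ copies. Finally,
$$r=wh\ge\tfrac12c_1\,n^{1/3}w^{2/3}.$$
This proves the theorem. ∎

## 8. Scope and remaining questions

**The bounds hold in a stronger model.** Below a critical node, Proposition 8 uses only that the leaf effects are positive semidefinite and sum to that node's effect. Lemma 4 uses only that each step touches one copy. So all three theorems remain true if the tester may apply arbitrary entangled measurements to a copy once it has measured $\lceil n/100\rceil$ of that copy's qubits individually in orthonormal bases.

**What is not settled.** For constant $\varepsilon$ and $\delta$, the worst-case cost of non-tolerant certification now lies between $\Omega(\sqrt n)$ and $O(n)$. We do not determine whether the linear bound of [GHO] is optimal. The same gap remains, up to logarithmic factors, for the least tolerance ratio $\kappa$ achievable with polynomially many copies. We do not know whether the exponent $1/3$ is optimal at constant accuracy. Our targets come from the probabilistic method, and we do not claim that they have small circuits.
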